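\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{core}{Corollary E}
\newtheorem*{thmf}{Theorem F}
\newtheorem*{etheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\s{\subseteq}
\newcommand\res{\mathbin{\upharpoonright}}
\DeclareMathOperator{\dom}{dom}

\title{Galvin's conjecture in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Inamdar proved in $\zfc$ that every finite colouring of pairs of reals takes at most two colours on some homeomorphic copy of the rationals. We study the corresponding statement for $k$-element sets, with $k!(k-1)!$ colours. After Cohen reals are added to a model of $\gch$, a set of reals satisfies it for every $k$ if and only if its cardinality is at least $\aleph_\omega$. So Galvin's conjecture can hold in all dimensions, without large cardinals and with the least possible value of the continuum. On the other hand, for every value of the continuum it can fail for triples, and Martin's Axiom refutes it for quadruples.
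\end{abstract}
\maketitle

\section{Introduction}

Our main result is the following Ramsey theorem.

\begin{thma}
Let $k\geq 2$ and let $V[G]$ be an extension of $V$ by any number of Cohen reals. In $V[G]$, let $X$ be a set of reals of cardinality at least $(\beth_k^+)^V$, let $K$ be a positive natural number, and let $c:[X]^k\to K$. Then there is $Y\s X$ homeomorphic to $\mathbb Q$ such that $|c``[Y]^k|\leq k!(k-1)!$.
\end{thma}

Say that a space $X$ has the \emph{Galvin property in dimension $k$} if this conclusion holds for every colouring of $[X]^k$ with finitely many colours. The number $k!(k-1)!$ cannot be lowered for any set of reals, by a colouring going back to Sierpi\'nski; see \cite[\S1]{RT1}. Theorem~A leads to an exact characterisation.

\begin{corb}
Suppose that $V$ satisfies $\gch$ and that $V[G]$ is an extension of $V$ by Cohen reals. In $V[G]$, a set of reals has the Galvin property in every dimension if and only if its cardinality is at least $\aleph_\omega$.

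In particular, it is consistent relative to $\zfc$ that $\mathbb R$ has the Galvin property in every dimension and $2^{\aleph_0}=\aleph_{\omega+1}$. No smaller value of the continuum is possible.
\end{corb}

Our second main result shows that no assumption on the size of the continuum can replace the forcing. Call a space \emph{crowded} if it is non-empty and has no isolated points. Call $c:[X]^k\to\omega$ \emph{wild} if $c``[Y]^k=\omega$ for every crowded $Y\s X$. Truncating a wild colouring gives, for each finite $K$, a colouring which takes $K$ colours on every copy of $\mathbb Q$.

\begin{thmc}
Every model of $\zfc$ has a ccc extension, with the same value of $2^{\aleph_0}$, in which there is a wild colouring of $[\mathbb R]^3$. In this extension no set of reals has the Galvin property in any dimension $k\geq3$.
\end{thmc}

We now describe the background. Galvin conjectured in 1970 that $\mathbb R$ has the above property in dimension $2$. Baumgartner \cite{Ba} showed that no countable Hausdorff space has it. Raghavan and Todor\v cevi\'c \cite{RT1} derived the conjecture from large cardinals, Eisworth \cite{Ei} weakened their hypothesis, and Inamdar removed it.

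\begin{etheorem}[Inamdar, \cite{In}]
Every uncountable set of reals has the Galvin property in dimension $2$. So does every regular space with a point-countable base which is not left-separated, and in particular every metric space which is not $\sigma$-discrete.
\end{etheorem}

The higher-dimensional conjecture, that $\mathbb R$ has the property in every dimension, is stated in \cite[\S1]{RT1}. The same authors later found an obstruction to it.

\begin{etheorem}[Raghavan and Todor\v cevi\'c, \cite{RT2}]
If $X$ is a Hausdorff space of cardinality $\aleph_n$, where $n<\omega$, then there is $c:[X]^{n+2}\to\omega$ which takes every colour on every copy of $\mathbb Q$ in $X$.
\end{etheorem}

They observed that the full conjecture therefore requires $2^{\aleph_0}\geq\aleph_{\omega+1}$, and asked for the largest class of spaces in which the bound $k!(k-1)!$ holds. As far as we know, small cardinality was the only known obstruction for sets of reals. The closest positive result is due to Shelah \cite{Sh}. Starting from a large cardinal, he forced a canonisation theorem for colourings of $[\mathbb R]^k$, for all $k$, which even gives uncountable sets. In his model the large cardinal becomes the continuum.

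Corollary~B shows that the cardinality obstruction can be the only one, and Theorem~C shows that it need not be. Together they give the independence of the higher-dimensional conjecture from $\zfc$ together with $2^{\aleph_0}=\aleph_{\omega+1}$, or with any larger admissible value.

\begin{proof}[Proof of Corollary~B]
Cardinals are preserved and $(\beth_k^+)^V=\aleph_{k+1}$. So one direction is Theorem~A, and the other is the theorem of \cite{RT2} just quoted. Adding $\aleph_\omega$ Cohen reals makes the continuum $\aleph_{\omega+1}$. Finally, $2^{\aleph_0}\neq\aleph_\omega$ by K\"onig's theorem.
\end{proof}

For a single dimension we do not obtain the exact threshold. In the model of Corollary~B, the property in dimension $k$ holds for sets of size at least $\aleph_{k+1}$ and fails for sets of size at most $\aleph_{k-2}$. For $k=2$ the two remaining sizes are covered by Inamdar's theorem. For $k\geq3$ we leave the sizes $\aleph_{k-1}$ and $\aleph_k$ open.

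\subsection{Further counterexamples}
One ingredient of Theorem~C is a new obstruction in $\zfc$, which has nothing to do with cardinality. For an ordinal $\lambda$, give ${}^\omega\lambda$ the product of the discrete topologies. Write $x<^*y$ if $x(n)<y(n)$ for all but finitely many $n$.

\begin{thmd}
If $X\s{}^\omega\lambda$ is well-ordered by $<^*$, then there is a wild colouring of $[X]^3$.
\end{thmd}

Part (iii) below shows that Inamdar's theorem on metric spaces does not extend to triples, even if one excludes unions of any prescribed number of discrete subspaces.

\begin{core}
There is a wild colouring of $[X]^3$ for
\begin{enumerate}
\item some set of reals $X$ of cardinality $\mathfrak b$;
\item every set of reals $X$ of cardinality less than $\mathfrak p$;
\item some metric space $X$ which is not a union of fewer than $\kappa$ discrete subspaces, for any given regular uncountable $\kappa$.
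\end{enumerate}
\end{core}

\begin{thmf}
Martin's Axiom implies that there is a wild colouring of $[\mathbb R]^4$.
\end{thmf}

We do not know whether Martin's Axiom together with $2^{\aleph_0}>\aleph_1$ decides the case of triples for $\mathbb R$ itself.

\subsection{Structure of the paper}
Section~\ref{secnotation} contains preliminaries. Theorem~A is proved in three steps: a lemma on trees in Section~\ref{sectrees}, a normal form for colourings in Section~\ref{secnormal}, and the construction of $Y$ in Section~\ref{secconstruction}. Section~\ref{secwinding} contains the proof of Theorem~D. Section~\ref{secline}, which relies only on Sections~\ref{secnotation} and~\ref{secwinding}, contains the proofs of Corollary~E and Theorems~C and~F.

\subsection{Discussion of the proof}
Making Cohen names uniform by an Erd\H os--Rado argument is an established method. It appears in Harrington's proof of the Halpern--L\"auchli theorem, and related arguments appear in \cite{Sh}. Lambie-Hanson and Zucker \cite{LZ} use it to find monochromatic somewhere dense grids in the Cohen model. Our Lemma~\ref{uniform} is a variant of Lambie-Hanson's higher-dimensional $\Delta$-system lemma \cite{LH}.

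The method reduces $c$ to a Borel function of Cohen reals. Blass's theorem \cite{Bl} gives $(k-1)!$ colours for continuous colourings on a perfect subtree, but this is not enough here. The points of $Y$ must converge to points already chosen, and those are generic and will leave the subtree. So we prove a version of Blass's theorem which survives arbitrary extensions of the nodes, Lemma~\ref{splitting}. A second difficulty is that $c$ depends on Cohen reals attached to sets of points, and not only to single points. We deal with this by coding all of these reals into one tree.

The counterexamples follow the scheme of \cite{Ba} and \cite{RT2}: replacing a suitable point of a tuple by a nearby point, later in a well-ordering, raises the colour by one. In those papers the old colour is recovered from a finite set mapping, and this is what restricts the cardinality. We recover it by continuity instead. In Theorem~D the colour is the number of turns which $(x(n),y(n),z(n))$ makes around the diagonal. Chains in $<^*$ are a familiar source of colourings through Todor\v cevi\'c's oscillation theory \cite{To}, but we need no unboundedness assumption.

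\section{Notation and preliminaries}\label{secnotation}

We identify a finite set of ordinals $a$ with its increasing enumeration. For a finite sequence $a$ and a set of indices $m$, we write $a[m]$ for the corresponding subsequence. For $v\in{}^{<\omega}2$, let $[v]$ be the set of elements of ${}^\omega2$ extending $v$. By a theorem of Sierpi\'nski \cite{Si}, every countable crowded metric space is homeomorphic to $\mathbb Q$.

Fix $\theta:\mathbb Z\to\omega$ which takes each value at arbitrarily large integers. If an integer-valued colouring $L$ takes all sufficiently large values on $[Y]^k$, then $\theta\circ L$ takes all colours there.

\begin{lemma}\label{levels}
Let $Y$ be a crowded metric space and let $\ell$ be an ordinal-valued function on $Y$. There is a crowded $Z\s Y$ such that either
\begin{enumerate}
\item $\ell$ is constant on $Z$, or
\item for every $z\in Z$, the set $\{z'\in Z\mid\ell(z')>\ell(z)\}$ is dense in $Z$.
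\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta$ be least such that $\{y\mid\ell(y)<\eta\}$ has a crowded subset $Z_0$. Non-empty open subsets of $Z_0$ are crowded. So for each $\xi<\eta$, the set $\{z\in Z_0\mid\ell(z)\geq\xi\}$ is dense in $Z_0$. If $\eta$ is a limit, then $Z_0$ satisfies (ii). If $\eta=\xi+1$, then $\{z\in Z_0\mid\ell(z)=\xi\}$ is dense in $Z_0$, hence crowded.
\end{proof}

If $\ell$ enumerates a well-ordering, then (ii) must hold. It follows that a wild colouring of $[X]^k$ gives one of $[X]^{k+1}$: colour a set according to its first $k$ elements.

If $\ell$ has finite range, then (i) must hold. So a metric space has a wild colouring in dimension $k$ as soon as both pieces of some partition into two pieces do. Both $\mathbb Q$ and $\mathbb R\setminus\mathbb Q$ embed into ${}^\omega2$. Hence in Theorems~C and~F and in Corollary~E(ii) we may work with ${}^\omega2$ in place of $\mathbb R$.

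\section{A splitting lemma for trees}\label{sectrees}

In this section $T$ is a finitely branching tree of finite sequences in which every node has at least two immediate successors. Its $n$th level is $T(n)$. We order the immediate successors of each node, and then order each level lexicographically.

A \emph{configuration} is a non-empty subset of a level of $T$. A configuration $E'$ \emph{extends} $E$ if it is obtained by replacing each node of $E$ by one extension of it. It \emph{splits $E$ at $s$} if it is obtained by replacing $s\in E$ by two distinct extensions, and each other node by one extension.

\begin{definition}
A \emph{dense colouring of dimension $j$} is a function $F$ with finite range, defined on a set of $j$-element configurations, such that
\begin{itemize}
\item every $j$-element configuration has an extension in $\dom(F)$;
\item if $u\in\dom(F)$ and $u'$ extends $u$, then $u'\in\dom(F)$ and $F(u')=F(u)$.
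\end{itemize}
A \emph{lift} is a map $e:T\to T$ such that $e(s)\supseteq s$ for all $s$, and which sends each level into a single level. We write $e(u)$ for $e``u$.
\end{definition}

We use the Halpern--L\"auchli theorem \cite{HL} in its dense matrix form.\footnote{It follows from the strong subtree form, \cite[Theorem~2.2]{LZ}. If it fails, choose levels $n_0<n_1<\cdots$ such that $n=n_{p+1}$ witnesses the failure for every colour and every tuple on level $n_p$. Restrict the trees to these levels. The first two levels of monochromatic strong subtrees then give a contradiction.}

\begin{fact}\label{HL}
Let $T_0,\dots,T_{j-1}$ be finitely branching rooted trees of height $\omega$ without terminal nodes, and let $\bigcup_n\prod_{i<j}T_i(n)$ be finitely coloured. There are $n_0$, nodes $s_i\in T_i(n_0)$ and a colour $v$ with the following property. For every $n\geq n_0$ there are $m\geq n$ and sets $D_i\s T_i(m)$ such that every node of $T_i(n)$ above $s_i$ has an extension in $D_i$, and all of $\prod_{i<j}D_i$ has colour $v$.
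\end{fact}

\begin{lemma}\label{denseHL}
Let $\chi$ be a finite colouring of all $j$-element configurations. There are a dense colouring $F$ of dimension $j$ and a lift $e$ such that $\chi(e(u))=F(u)$ for all $u\in\dom(F)$.
\end{lemma}
\begin{proof}
Say that a lift $e$ \emph{settles} $u$ if $\chi(e(u'))$ is the same for all $u'$ extending $u$. In that case $e\circ e'$ settles $u$ with the same value, for any lift $e'$.

Given any $e$ and $u$, apply Fact~\ref{HL} to the cones above the nodes of $u$ and the colouring $\chi\circ e$. We obtain an extension $u'=\{s_0,\dots,s_{j-1}\}$ of $u$. Let $e'$ be a lift which, on each level from that of $u'$ onwards, sends the nodes above $s_i$ into the corresponding $D_i$. Then $e\circ e'$ settles $u'$.

Enumerate the $j$-element configurations as $\langle u_p\mid p<\omega\rangle$. By the above, we can choose lifts $e^p$ and extensions $u'_p$ of $u_p$ such that $u_p'$ lies on a level greater than $p$, and all $e^n$ with $n>p$ settle $u'_p$ with the same value. Define $e$ to agree with $e^n$ on $T(n)$. Then $e$ settles every $u_p'$. Let $F$ be the restriction of $\chi\circ e$ to the extensions of the configurations $u_p'$.
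\end{proof}

\begin{lemma}\label{splitting}
Let $F$ be a dense colouring of dimension $k$. There are a set $C$ of at most $(k-1)!$ colours and a family $\mathcal G$ of configurations such that
\begin{enumerate}
\item $\mathcal G$ contains a singleton and is closed under extension;
\item for all $E\in\mathcal G$ and $s\in E$, some member of $\mathcal G$ splits $E$ at $s$;
\item every $k$-element subset of a member of $\mathcal G$ is in $\dom(F)$ and has its colour in $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{splitter} is a triple of lifts $\mu=(\mu^*,\mu^0,\mu^1)$ which send each level into one common level, and such that $\mu^0(s)\neq\mu^1(s)$ for all $s$. For a configuration $E$ and $s\in E$, let
$$\mu(E,s):=\mu^*``(E\setminus\{s\})\cup\{\mu^0(s),\mu^1(s)\}.$$
We shall find a splitter $\mu$ and dense colourings $F_j$ of dimension $j$, with $F_k=F$, such that the following holds for $1\leq j<k$.
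\begin{itemize}
\item[$(*)_j$] If $u=\{s_0<\dots<s_{j-1}\}$ is in $\dom(F_j)$, then each $\mu(u,s_i)$ is in $\dom(F_{j+1})$, and
$F_j(u)=\langle F_{j+1}(\mu(u,s_i))\mid i<j\rangle$.
\end{itemize}
Two operations on $\mu$ preserve $(*)_j$. The first is to extend the values of its three lifts. The second is to replace $\mu$ by $\mu\circ e:=(\mu^*\circ e,\mu^0\circ e,\mu^1\circ e)$ for a lift $e$; here we use that $e(u)$ extends $u$ and has $e(s_i)$ as its $i$th node.

Start with any splitter and proceed by downward recursion on $j$. Suppose that $F_{j+1},\dots,F_k$ have been found. On each level there are finitely many pairs $(u,s)$ with $|u|=j$ and $s\in u$. Treating them one at a time with the first operation, arrange that $\mu(u,s)\in\dom(F_{j+1})$ for all of them. Apply Lemma~\ref{denseHL} to
$$\chi(u):=\langle F_{j+1}(\mu(u,s_i))\mid i<j\rangle$$
to obtain $F_j$ and $e$, and replace $\mu$ by $\mu\circ e$. This secures $(*)_j$.

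Now fix $u_0\in\dom(F_1)$. Let $C_1:=\{F_1(u_0)\}$ and $C_{j+1}:=\{v(i)\mid v\in C_j,\ i<j\}$. Then $C:=C_k$ has at most $(k-1)!$ elements. Let $\mathcal G$ consist of the configurations $E$ such that every non-empty $u\s E$ with $|u|\leq k$ is in $\dom(F_{|u|})$ and has its colour in $C_{|u|}$. Clauses (i) and (iii) are immediate.

For (ii), we check that $\mu(E,s)\in\mathcal G$. A subset of $\mu(E,s)$ which omits one of $\mu^0(s),\mu^1(s)$ extends a subset of $E$. A subset of size $j+1\leq k$ which contains both is $\mu(u,s)$ for some $j$-element $u\s E$, and then $(*)_j$ applies.
\end{proof}

\section{A normal form for colourings}\label{secnormal}

The \emph{pattern} of a pair $(a,a')$ of finite sets of ordinals records, for all $p$ and $p'$, which of $<,=,>$ holds between $a(p)$ and $a'(p')$. Given functions $\phi_i$ on $k$-element sets of ordinals, call $H$ \emph{uniform} for them if, for $a,a'\in[H]^k$, the truth of $\phi_i(a)=\phi_{i'}(a')$ depends only on $i$, $i'$ and the pattern of $(a,a')$.

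\begin{lemma}\label{uniform}
Let $k\geq1$ and $\kappa=\beth_k^+$. Let $\phi_i$, for $i<\omega$, be ordinal-valued functions on $[\kappa]^k$, and let $t:[\kappa]^k\to2^{\aleph_0}$. There is a uniform $H\s\kappa$ of order type $\omega_1$ such that $t$ is constant on $[H]^k$.
\end{lemma}
\begin{proof}
We use induction on $k$. Let $k=1$. By the $\Delta$-system lemma, $\kappa$ many of the countable sets $\{\phi_i(\alpha)\mid i<\omega\}$ form a $\Delta$-system, with root $R$ say. Each of
$$t(\alpha),\qquad\{(i,\phi_i(\alpha))\mid\phi_i(\alpha)\in R\},\qquad\{(i,i')\mid\phi_i(\alpha)=\phi_{i'}(\alpha)\}$$
takes at most $2^{\aleph_0}$ values, so we may thin out to make them constant. The resulting set is uniform.

Let $k\geq2$ and $\nu:=\beth_{k-1}$. For large regular $\Omega$, take $M\prec H(\Omega)$ of size $2^\nu$ which contains the given functions, includes $2^\nu+1$, and is closed under $\nu$-sequences. Let $\delta:=M\cap\kappa$, an ordinal below $\kappa$. For $b\in[\delta]^{k-1}$ put $\psi_i(b):=\phi_i(b,\delta)$.

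We choose an increasing sequence $\langle z_\xi\mid\xi<\nu^+\rangle$ below $\delta$. At stage $\xi$, let $H_\xi:=\{z_\eta\mid\eta<\xi\}$. Let $P_\xi$ consist of all $\phi_i(a)$ with $a\in[H_\xi]^k$, together with those $\psi_i(b)$ with $b\in[H_\xi]^{k-1}$ which belong to $M$. Choose $z=z_\xi$ above $H_\xi$ so that for all $b,b'\in[H_\xi]^{k-1}$, all $i,i'$ and all $\gamma\in P_\xi$,
\begin{enumerate}
\item $t(b,z)=t(b,\delta)$;
\item $\phi_i(b,z)=\gamma$ if and only if $\psi_i(b)=\gamma$;
\item $\phi_i(b,z)=\phi_{i'}(b',z)$ if and only if $\psi_i(b)=\psi_{i'}(b')$.
\end{enumerate}
These are at most $\nu$ requirements on $z$, each with parameters in $M$. So their list is in $M$. As $\delta$ meets them, so does some $z\in M\cap\kappa$. Let $H':=\{z_\xi\mid\xi<\nu^+\}$.

Let $b\in[H_\xi]^{k-1}$. If $\psi_i(b)\in M$, then $\phi_i(b,z_\xi)=\psi_i(b)$ by (ii). Otherwise $\phi_i(b,z_\xi)\in P_{\xi+1}\setminus P_\xi$, and we give this ordinal the \emph{code} $(z_\xi,\psi_i(b))$. Every ordinal $\gamma$ which does not arise in the latter way receives the code $(\delta,\gamma)$. Since the sets $P_\xi$ increase, (iii) shows that the coding is well defined and injective. For $b\in[H']^{k-1}$, let $(\zeta_i(b),\eta_i(b))$ be the code of $\psi_i(b)$. Thus, for $z\in H'$ above $b$, the code of $\phi_i(b,z)$ is
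$$(\zeta_i(b),\eta_i(b))\ \text{ if }\psi_i(b)\in M,\qquad (z,\psi_i(b))\ \text{ otherwise.}$$

The set $H'$ has order type $\beth_{k-1}^+$. Apply the induction hypothesis on $H'$ to the functions $\psi_i$, $\zeta_i$, $\eta_i$ and $b\mapsto\max(b)$, and to the colouring
$$b\mapsto\bigl(t(b,\delta),\{i\mid\psi_i(b)\in M\}\bigr).$$
Let $H$ be the result. By (i), $t$ is constant on $[H]^k$. For $a\in[H]^k$, each entry of the code of $\phi_i(a)$ is the value of one of these functions at the first or at the last $k-1$ elements of $a$. Which function and which elements are used does not depend on $a$. Two ordinals are equal exactly when their codes are, so $H$ is uniform for the $\phi_i$.
\end{proof}

\begin{lemma}\label{owners}
Let $H_0$ have order type $\omega_1$ and be uniform for the functions $\phi_i$ on $[H_0]^k$. Let $H$ consist of the elements of $H_0$ in positions $\omega\cdot(n+1)$, for $n<\omega$. There are sets $m_i\s k$ and functions $\psi_i$ on $[H]^{|m_i|}$ such that
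\begin{enumerate}
\item $\phi_i(a)=\psi_i(a[m_i])$ for all $a\in[H]^k$;
\item if $\psi_i(b)=\psi_{i'}(b')$, then $b=b'$ and $\psi_i=\psi_{i'}$.
\end{enumerate}
Here $p\notin m_i$ if and only if changing only the entry in position $p$ of an element of $[H_0]^k$ never changes the value of $\phi_i$.
\end{lemma}
\begin{proof}
Define $m_i$ by the last sentence. By uniformity, if $p\in m_i$ then changing only the entry in position $p$ always changes $\phi_i$.

If $a,a'\in[H_0]^k$ and $a[m_i]=a'[m_i]$, then $\phi_i(a)=\phi_i(a')$. Indeed, each of $a,a'$ can be turned into their coordinatewise minimum by lowering entries one at a time, from left to right, and only positions outside $m_i$ are affected. There are infinitely many elements of $H_0$ below $H$ and between any two of its elements. So every $b\in[H]^{|m_i|}$ is $a[m_i]$ for some $a\in[H_0]^k$, and we put $\psi_i(b):=\phi_i(a)$. This gives (i).

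Suppose that $\psi_i(b)=\psi_{i'}(b')$ and $\beta\in b\setminus b'$. Let $\beta'$ be the successor of $\beta$ in $H_0$. Choose $a,a'$ with $a[m_i]=b$ and $a'[m_{i'}]=b'$, taking the additional elements outside $H\cup\{\beta'\}$. Let $a^*$ be $a$ with $\beta$ replaced by $\beta'$. Then $(a^*,a')$ and $(a,a')$ have the same pattern, so $\phi_i(a^*)=\phi_{i'}(a')=\phi_i(a)$. This is impossible, as the position of $\beta$ is in $m_i$. By symmetry, $b=b'$.

Finally, let $b^*\in[H]^{|b|}$, and choose any $a,a'$ with $a[m_i]=a'[m_{i'}]=b$. Some increasing map from $a\cup a'$ into $H_0$ sends $b$ to $b^*$. By uniformity, $\psi_i(b^*)=\psi_{i'}(b^*)$.
\end{proof}

Let $\mathbb C$ be the Cohen forcing whose conditions are the finite partial functions from $\{b\s\omega\mid1\leq|b|\leq k\}$ to ${}^{<\omega}2$, ordered by pointwise extension. It adds a real $g_b\in{}^\omega2$ for each such $b$.

\begin{lemma}\label{normal}
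Let $V[G]$, $X$ and $c$ be as in Theorem~A. In $V[G]$ there are an inner model $W\supseteq V$, a family $\langle g_b\rangle$ which is $\mathbb C$-generic over $W$, distinct points $x_n\in X$ for $n<\omega$, and Borel functions $B$ and $B'$ coded in $W$, such that for all $n<\omega$ and $a\in[\omega]^k$,
$$x_n=B'(g_{\{n\}})\quad\text{and}\quad c(\{x_n\mid n\in a\})=B(\langle g_{a[m]}\mid\emptyset\neq m\s k\rangle).$$
\end{lemma}
\begin{proof}
Regard $G$ as a function from a cardinal $\lambda$ to $2$, generic for the finite partial functions. Let $\kappa:=(\beth_k^+)^V$. Then $\lambda\geq\kappa$, since otherwise the continuum of $V[G]$ would be at most $(\beth_k)^V$. Fix distinct $r_\alpha\in X$ for $\alpha<\kappa$.

By the ccc, a name for a real is read by a Borel function from countably many coordinates. So $V$ contains an assignment of Borel codes $B'_\alpha$, $B_a$ and ordinals $\sigma_i(\alpha),\rho_i(a)<\lambda$ to all $\alpha<\kappa$ and $a\in[\kappa]^k$, such that
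$$r_\alpha=B'_\alpha(\langle G(\sigma_i(\alpha))\mid i<\omega\rangle),\qquad c(\{r_\alpha\mid\alpha\in a\})=B_a(\langle G(\rho_i(a))\mid i<\omega\rangle).$$
We take each $B'_\alpha$ to be real-valued and each $B_a$ to have values in $K$.

Work in $V$. Fix an injection $\iota:[\kappa]^{\leq k}\times\omega\to\lambda$. Let $\langle\phi_i\mid i<\omega\rangle$ list the functions $a\mapsto\sigma_n(\min(a))$, $a\mapsto\rho_n(a)$ and $a\mapsto\iota(a[m],n)$, for $n<\omega$ and $m\s k$. Let $t(a):=(B'_{\min(a)},B_a)$. Apply Lemmas~\ref{uniform} and~\ref{owners}, and let $h:\omega\to H$ be the increasing enumeration.

For $j\leq k$, list without repetition the functions $\psi_i$ with $|m_i|=j$ as $\langle\psi^j_n\mid n<\omega\rangle$. There are infinitely many of them because of $\iota$. For $b\in[\omega]^j$ put
$$g_b(n):=G(\psi^j_n(h``b)).$$
By Lemma~\ref{owners}(ii), distinct pairs $(b,n)$ use distinct coordinates of $G$. Hence $\langle g_b\mid b\neq\emptyset\rangle$ is $\mathbb C$-generic over $W:=V[g_\emptyset]$.

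Let $x_n:=r_{h(n)}$. By Lemma~\ref{owners}(i), the sequence $\langle G(\rho_i(h``a))\mid i<\omega\rangle$ is obtained from $\langle g_{a[m]}\mid m\s k\rangle$ by selecting digits, according to a rule in $V$ which does not depend on $a$. For the functions $a\mapsto\sigma_n(\min(a))$ we have $m_i\s\{0\}$. So $\langle G(\sigma_i(h(n)))\mid i<\omega\rangle$ is obtained in the same way from $g_\emptyset$ and $g_{\{n\}}$. Since $t$ is constant, substituting $g_\emptyset$ gives the required $B$ and $B'$.
\end{proof}

\section{The construction of the copy}\label{secconstruction}

We prove Theorem~A. Fix $W$, $\langle g_b\rangle$, $\langle x_n\rangle$, $B$ and $B'$ as in Lemma~\ref{normal}, and let $\Gamma\s\mathbb C$ be the generic filter.

Define a tree $T$ by recursion. Its root is the empty sequence. The immediate successors of $s\in T(n)$ are the sequences $s^\frown\langle f\rangle$, where $f$ is any function from ${}^{<k}T(n)$ to $2$. This tree meets the assumptions of Section~\ref{sectrees}. For a sequence $(s_0,\dots,s_{j})$ of nodes of $T(n)$, with $j<k$, define $w(s_0,\dots,s_j)\in{}^n2$ by
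$$w(s_0,\dots,s_j)(i):=s_j(i)(s_0\res i,\dots,s_{j-1}\res i).$$
Extending the nodes extends this word. The next lemma says that the words attached to different subsequences can be extended independently.

\begin{lemma}\label{free}
Let $\bar s=(s_0,\dots,s_{N-1})$ enumerate a configuration without repetition. For each non-empty $m\s N$ with $|m|\leq k$, let $v_m\in{}^{<\omega}2$ extend $w(\bar s[m])$. Then there are $s'_j\supseteq s_j$, on a common level, such that $w(\bar s'[m])\supseteq v_m$ for all such $m$.
\end{lemma}
\begin{proof}
Lengthen the $v_m$ to a common length, and extend the nodes one level at a time. Suppose that level $i$ has been reached. The digit $w(\bar s'[m])(i)$ is the value of the function $s'_{\max(m)}(i)$ at $\langle s'_j\res i\mid j\in m,\ j<\max(m)\rangle$. The nodes $s'_j\res i$ are distinct. So different sets $m$ with the same maximum refer to different arguments, and all these digits can be prescribed at once.
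\end{proof}

Work in $W$. Say that an enumeration $\bar s$ of a $k$-element configuration \emph{decides $v$} if $B$ has the value $v$ on a comeagre subset of
$$\prod_{\emptyset\neq m\s k}[w(\bar s[m])].$$
This is preserved when the nodes are extended. As $B$ has the Baire property, Lemma~\ref{free} shows that every $\bar s$ can be extended so as to decide a value.

Let $\dom(F)$ consist of the $k$-element configurations $u$ all of whose $k!$ enumerations decide a value. Let $F(u)$ assign to each permutation of $k$ the value decided by the corresponding rearrangement of the lexicographic enumeration of $u$. Then $F$ is a dense colouring. Take $C$ and $\mathcal G$ from Lemma~\ref{splitting}, and let $C^*$ be the set of all values of members of $C$. Then $|C^*|\leq k!(k-1)!$.

A \emph{position} of length $N$ is a pair $(\bar s,\bar y)$, where $\bar s$ enumerates an $N$-element member of $\mathcal G$, in any order, and $\bar y=(y_0<\dots<y_{N-1})$ is a sequence of natural numbers. Let $p(\bar s,\bar y)\in\mathbb C$ be the condition
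$$\bar y[m]\mapsto w(\bar s[m])\qquad(\emptyset\neq m\s N,\ |m|\leq k).$$
The position is \emph{true} if $p(\bar s,\bar y)\in\Gamma$. By genericity, there is a true position of length $1$.

Let $(\bar s,\bar y)$ be true and let $a=\bar y[m_0]$ have size $k$. Then $\bar s[m_0]$ decides some $v\in C^*$, and $\langle g_{a[m]}\mid\emptyset\neq m\s k\rangle$ is a Cohen generic point over $W$ of the corresponding product. By Lemma~\ref{normal},
\begin{equation}\label{colours}
c(\{x_n\mid n\in a\})=v\in C^*.
\end{equation}

\begin{lemma}\label{step}
Let $(\bar s,\bar y)$ be a true position of length $N$, let $i<N$, and let $\varepsilon>0$ be rational. There is a true position $(\bar s'',\bar y^\frown\langle y\rangle)$ such that $|x_y-x_{y_i}|<\varepsilon$.
\end{lemma}
\begin{proof}
We give a density argument in $W$. Let $q$ be any condition stronger than $p(\bar s,\bar y)$. Strengthening $q$, we may assume that $B'$ maps a comeagre subset of $[q(\{y_i\})]$ into an interval of length less than $\varepsilon$.

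By Lemma~\ref{free}, extend $\bar s$ to $\bar s'$ so that $w(\bar s'[m])\supseteq q(\bar y[m])$ for all non-empty $m\s N$ of size at most $k$. By Lemma~\ref{splitting}(i), $\bar s'$ enumerates a member of $\mathcal G$. By Lemma~\ref{splitting}(ii), there is an enumeration $\bar s''$ of a member of $\mathcal G$ with $s''_j\supseteq s'_j$ for $j<N$ and $s''_N\supseteq s'_i$. Let $y$ be larger than every number occurring in $\dom(q)$, and put $p'':=p(\bar s'',\bar y^\frown\langle y\rangle)$.

On subsets of $\bar y$, the values of $p''$ extend those of $q$. All other sets in $\dom(p'')$ contain $y$ and so are outside $\dom(q)$. Hence $p''$ and $q$ are compatible. Moreover, both $p''(\{y\})$ and $p''(\{y_i\})$ extend $w(s_i')$, which extends $q(\{y_i\})$. So $p''$ forces $|B'(g_{\{y\}})-B'(g_{\{y_i\}})|<\varepsilon$.

Since $q$ was arbitrary, $\Gamma$ contains such a condition $p''$.
\end{proof}

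\begin{proof}[Proof of Theorem~A]
In $V[G]$, start from a true position of length $1$ and apply Lemma~\ref{step} repeatedly, treating each pair $(i,\varepsilon)$ at some stage. We obtain $y_0<y_1<\cdots$, every non-empty initial segment of which belongs to a true position. Let $Y:=\{x_{y_n}\mid n<\omega\}$. The points $x_n$ are distinct, so $Y$ is crowded, and hence homeomorphic to $\mathbb Q$. By \eqref{colours}, $c``[Y]^k\s C^*$.
\end{proof}

\section{A winding number}\label{secwinding}

\begin{definition}
A well-ordering $\prec$ of a metric space $X$ is \emph{approximable} if there are strict linear orders $<_n$ on $X$, each open as a subset of $X^2$, such that whenever $x\prec y$ we have $x<_ny$ for all but finitely many $n$.
\end{definition}

\begin{thm}\label{winding}
If a metric space $X$ has an approximable well-ordering, then there is a wild colouring of $[X]^3$.
\end{thm}
\begin{proof}
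For distinct $x,y,z\in X$, define $p_n(x,y,z)$ from their arrangement in $<_n$-increasing order, as follows:
$$\begin{array}{c|cccccc}
\text{arrangement}&xyz&yxz&yzx&zyx&zxy&xzy\\ \hline
p_n(x,y,z)&0&1&2&3&4&5
\end{array}$$
Let $d_n(x,y,z)$ be the element of $\{-2,-1,0,1,2,3\}$ congruent to $p_{n+1}(x,y,z)-p_n(x,y,z)$ modulo $6$. The sequence $p_n(x,y,z)$ is eventually constant, so we may define
$$\operatorname{wind}(x,y,z):=\sum_{n<\omega}d_n(x,y,z).$$
The table shows that $p_n(y,z,x)\equiv p_n(x,y,z)-2\pmod6$. Therefore
\begin{equation}\label{cyclic}
\operatorname{wind}(y,z,x)=\operatorname{wind}(x,y,z).
\end{equation}

\begin{claim}
Let $x\prec y\prec z$. If $x'$ is sufficiently close to $x$ and $z\prec x'$, then $\operatorname{wind}(x',y,z)=\operatorname{wind}(x,y,z)+2$.
\end{claim}
\begin{proof}
Fix $N$ such that $x<_ny<_nz$ for all $n\geq N$. The orders are open, so for $x'$ close to $x$ we have $p_n(x',y,z)=p_n(x,y,z)$ for all $n\leq N$. Thus the terms with $n<N$ in the two sums agree, and $d_n(x,y,z)=0$ for $n\geq N$.

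For $n\geq N$ we have $y<_nz$, so $p_n(x',y,z)\in\{0,1,2\}$. Hence, for these $n$, the number $d_n(x',y,z)$ equals the integer $p_{n+1}(x',y,z)-p_n(x',y,z)$, and the sum telescopes. Now $p_N(x',y,z)=0$, while $p_n(x',y,z)=2$ for all large $n$, because $y\prec z\prec x'$.
\end{proof}

For $x\prec y\prec z$, put $L(\{x,y,z\}):=\lfloor\operatorname{wind}(x,y,z)/2\rfloor$. For $x'$ as in the claim, \eqref{cyclic} gives
$$L(\{y,z,x'\})=L(\{x,y,z\})+1.$$
Let $Y\s X$ be crowded, and apply Lemma~\ref{levels} to the enumeration of $\prec$ to obtain $Z\s Y$. For each triple in $Z$, such an $x'$ can be found in $Z$. So $L$ takes all sufficiently large values on $[Z]^3$, and $\theta\circ L$ is wild.
\end{proof}

\begin{proof}[Proof of Theorem~D]
Let $x<_ny$ if $x(n)<y(n)$, or if $x(n)=y(n)$ and $x$ precedes $y$ lexicographically. These are open linear orders which approximate $<^*$ on $X$. Apply Theorem~\ref{winding}.
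\end{proof}

\section{Counterexamples on the real line}\label{secline}

We start with a standard kind of coding poset.

\begin{lemma}\label{coding}
Let $X\s{}^\omega2$ be infinite and let $\prec$ well-order $X$. Let $f:X\to A$, where $A=\prod_{i<\omega}A_i$ is a product of non-empty countable discrete spaces. There is a $\sigma$-centred poset of size $|X|$, with $|X|$ dense subsets, such that any filter meeting these dense sets yields
\begin{enumerate}
\item a sequence of orders witnessing that $\prec$ is approximable;
\item a function $h:X\to\omega$ and continuous maps $\pi_m:{}^\omega2\to A$ such that $\pi_m(x)=f(x)$ whenever $x\in X$ and $h(x)\leq m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a linear order on ${}^\omega2$ \emph{basic} if, for some $r$ and some linear order on ${}^r2$, it compares two points by their first $r$ digits when these differ, and lexicographically otherwise. Basic orders are open, there are countably many of them, and every linear order on a finite subset of ${}^\omega2$ extends to one.

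A condition is a pair $(\sigma,F)$. Here $F\s X$ is finite and $\sigma=\langle(<_n,f_n)\mid n<N\rangle$, where $<_n$ is basic and $f_n:{}^\omega2\to\prod_{i<n}A_i$ is continuous. An extension may enlarge $F$ and lengthen $\sigma$. Each new entry must be \emph{correct on $F$}, which means that $<_n$ agrees with $\prec$ on $F$ and that $f_n(x)=f(x)\res n$ for $x\in F$. By compactness there are only countably many $\sigma$. Finitely many conditions with the same $\sigma$ have a common extension, so the poset is $\sigma$-centred.

It is dense to put a given point into $F$, and dense to make $\sigma$ longer than a given number. A filter meeting these sets gives a sequence $\langle(<_n,f_n)\mid n<\omega\rangle$ which is eventually correct on each finite subset of $X$. This gives (i). For (ii), choose $h(x)$ so that $f_n(x)=f(x)\res n$ for all $n\geq h(x)$, and put $\pi_m(y)(i):=f_{m+i+1}(y)(i)$.
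\end{proof}

\begin{proof}[Proof of Corollary~E]
For (i), apply Theorem~D to a $<^*$-increasing sequence of length $\mathfrak b$ in ${}^\omega\omega$, which is homeomorphic to the irrationals.

For (ii), Bell's theorem \cite{Be} says that fewer than $\mathfrak p$ dense subsets of a $\sigma$-centred poset are met by a filter. Apply Lemma~\ref{coding}(i) and Theorem~\ref{winding}.

For (iii), choose an increasing sequence $x_\delta\in{}^\omega\kappa$ cofinal in each $\delta<\kappa$ of cofinality $\omega$. If $\delta<\delta'$ then $x_\delta<^*x_{\delta'}$, so Theorem~D applies to the set $X$ of these sequences. If $\{x_\delta\mid\delta\in S\}$ is discrete, then each of its points is isolated by a finite initial segment, and $S$ is non-stationary by Fodor's lemma. So $X$ is not a union of fewer than $\kappa$ discrete subspaces.
\end{proof}

\subsection{Triples}
We prove Theorem~C by a finite support iteration of length $\omega_1$ of the posets from Lemma~\ref{coding}.

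Let $X_\gamma$ be the Cantor space of the $\gamma$th intermediate model. For $x\in X_\gamma$, let the \emph{level} $\ell(x)\leq\gamma$ be the least $\beta$ with $x\in X_\beta$. Stage $\beta$ will add a function $h_\beta:X_\beta\to\omega$, and we put $h_\beta(x):=0$ when $\ell(x)>\beta$. At stage $\gamma$, force with the poset for $X_\gamma$, any well-ordering of $X_\gamma$, and the function
$$f_\gamma:X_\gamma\to(\gamma+1)\times{}^\gamma\omega,\qquad f_\gamma(x):=(\ell(x),\langle h_\beta(x)\mid\beta<\gamma\rangle).$$
Here $\gamma+1$ is discrete. This adds $h_\gamma$ and continuous maps $\pi_{\gamma,m}$ such that
\begin{equation}\label{guess}
\pi_{\gamma,m}(x)=f_\gamma(x)\quad\text{whenever $x\in X_\gamma$ and $h_\gamma(x)\leq m$.}
\end{equation}
The iteration is ccc, and each iterand has size continuum, so the value of the continuum does not change.

From now on work in the final model. There ${}^\omega2=\bigcup_{\gamma<\omega_1}X_\gamma$. The maps $\pi_{\gamma,m}$, interpreted by their codes, are continuous on all of ${}^\omega2$. Each $X_\gamma$ has an approximable well-ordering, so $[X_\gamma]^3$ has a wild colouring $c_\gamma$. It remains to handle triples with three different levels.

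A \emph{label} is a triple $a=(x_a,\ell_a,e_a)$ with $x_a\in{}^\omega2$, $\ell_a<\omega_1$ and $e_a:\omega_1\to\omega$. We call $\ell_a$ its level. Each $x\in{}^\omega2$ has the labels
$$\hat x:=(x,\ell(x),\langle h_\beta(x)\mid\beta<\omega_1\rangle)\quad\text{and}\quad x^{\gamma,m}:=(x,\pi_{\gamma,m}(x)),$$
where the last entry of $x^{\gamma,m}$ is extended by zeros from $\gamma$ onwards. The level of $x^{\gamma,m}$ is at most $\gamma$.

We define $\Lambda(\{a,b,d\})<\omega$ for labels with $\ell_a<\ell_b<\ell_d$, by recursion on the highest level. Put
$$\gamma:=\ell_b,\qquad m:=e_a(\gamma),\qquad d':=(x_d)^{\gamma,m},$$
and let
$$\Lambda(\{a,b,d\}):=\begin{cases}0&\text{if }\ell_{d'}\in\{\ell_a,\ell_b\};\\ \Lambda(\{a,b,d'\})+1&\text{otherwise.}\end{cases}$$
The highest level in $\{a,b,d'\}$ is $\gamma<\ell_d$, so this is a legitimate recursion.

\begin{lemma}\label{finiteuse}
Let $\ell_a<\ell_b<\ell_d$. There are $n<\omega$ and a finite $D\s\ell_d$ such that $\Lambda(\{a,b,d\})$ does not change if each of the three labels is replaced by one with the same level, the same first $n$ digits of its real, and the same restriction of its last entry to $D$.
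\end{lemma}
\begin{proof}
We use induction on $\ell_d$, with the notation above. Putting $\gamma$ into $D$ fixes $m$. By the continuity of $\pi_{\gamma,m}$, a large enough $n$ then fixes $\ell_{d'}$. This suffices in the first case of the definition. In the second case, let $n'$ and $D'\s\gamma$ work for $\{a,b,d'\}$. Take $D:=D'\cup\{\gamma\}$, and take $n\geq n'$ so large that $x_d\res n$ also determines $e_{d'}\res D'$.
\end{proof}

For reals $x,y,z$ of distinct levels, put $L(\{x,y,z\}):=\Lambda(\{\hat x,\hat y,\hat z\})$.

\begin{lemma}\label{plusone}
Let $x,y,z$ have distinct levels, of which $\gamma:=\ell(z)$ is the highest, and suppose that $h_\gamma(x)\leq h_\gamma(y)$. If $x'$ is sufficiently close to $x$ and $\ell(x')>\gamma$, then $L(\{y,z,x'\})=L(\{x,y,z\})+1$.
\end{lemma}
\begin{proof}
Let $m:=h_\gamma(y)$. The first step in computing $\Lambda(\{\hat y,\hat z,\widehat{x'}\})$ replaces $\widehat{x'}$ by $(x')^{\gamma,m}$. Take $n$ and $D\s\gamma$ from Lemma~\ref{finiteuse} for $\{\hat x,\hat y,\hat z\}$. By \eqref{guess}, the labels $x^{\gamma,m}$ and $\hat x$ have the same level, and their last entries agree below $\gamma$. By continuity, if $x'$ is close to $x$ then $(x')^{\gamma,m}$ agrees with $\hat x$ in its level, in its first $n$ digits, and on $D$. So the second case of the definition applies, and
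$$\Lambda(\{\hat y,\hat z,\widehat{x'}\})=\Lambda(\{\hat y,\hat z,(x')^{\gamma,m}\})+1=\Lambda(\{\hat x,\hat y,\hat z\})+1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~C]
Colour a triple by $c_\gamma$ if all its points have level $\gamma$, by $\theta\circ L$ if its levels are distinct, and by $0$ otherwise. Given a crowded $Y$, take $Z\s Y$ from Lemma~\ref{levels}. If $\ell$ is constant on $Z$, then all colours appear because $c_\gamma$ is wild.

Otherwise $Z$ contains a triple with distinct levels. The two lower points of any such triple can be named so that Lemma~\ref{plusone} applies, and the point $x'$ can be found in $Z$. The new triple again has distinct levels. So $L$ takes all sufficiently large values on $Z$, and again all colours appear.

Thus $[{}^\omega2]^3$ has a wild colouring. The remarks in Section~\ref{sectrees}'s preceding section, Section~\ref{secnotation}, transfer it to $\mathbb R$ and to all higher dimensions. Its restriction to any subset is still wild.
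\end{proof}

\subsection{Quadruples}

\begin{lemma}\label{sections}
Assume Martin's Axiom. Let $X\s{}^\omega2$ with $|X|<2^{\aleph_0}$, and let $d:[X]^3\to\omega$. There are continuous $g_b:{}^\omega2\to\omega$, for $b\in[X]^2$, such that every $s\in[X]^3$ has an element $x$ with $d(s)=g_{s\setminus\{x\}}(x)$.
\end{lemma}
\begin{proof}
A condition is a finite $F\s X$ together with functions $\langle g_b\mid b\in[F]^2\rangle$ which satisfy the conclusion on $[F]^3$. Conditions are ordered by extension.

Suppose that conditions on $F$ and $F'$ agree on $[F\cap F']^2$. For each pair $b$ meeting both $F\setminus F'$ and $F'\setminus F$, choose a continuous $g_b$ with $g_b(x)=d(b\cup\{x\})$ for all $x\in(F\cup F')\setminus b$. Every triple in $F\cup F'$ which lies in neither $F$ nor $F'$ includes such a pair. So the two conditions are compatible.

There are only countably many continuous functions from ${}^\omega2$ to $\omega$. Hence the poset is ccc by the $\Delta$-system lemma. Taking $F'$ to be a singleton shows that it is dense to put any given point into $F$. A filter meeting these $|X|$ dense sets gives the result.
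\end{proof}

\begin{proof}[Proof of Theorem~F]
Let $\prec$ well-order ${}^\omega2$ in type $2^{\aleph_0}$. By recursion on $z$, we define $L$ on the quadruples with maximum $z$, and continuous functions $g^z_b$ for the pairs $b$ below $z$. First, if $y\prec z$ and $b$ is a pair below $y$, put
$$L(b\cup\{y,z\}):=g^y_b(z)+1.$$
Then obtain the functions $g^z_b$ by applying Lemma~\ref{sections} to the set of predecessors of $z$ and the colouring $s\mapsto L(s\cup\{z\})$.

Consider a quadruple $s\cup\{z\}$ with maximum $z$. There is $x\in s$ such that $L(s\cup\{z\})=g^z_b(x)$, where $b:=s\setminus\{x\}$. If $z\prec x'$ and $x'$ is close to $x$, then
$$L(b\cup\{z,x'\})=g^z_b(x')+1=L(s\cup\{z\})+1.$$
By Lemma~\ref{levels}, $L$ takes all sufficiently large values on every crowded set. So $\theta\circ L$ is wild.
\end{proof}

\end{document}
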